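\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\D}{\mathscr{D}}

\begin{document}

\title[Fej\'er means at the $L_1$ endpoint]{Fej\'er means on amenable group von Neumann algebras at the $L_1$ endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every F\o lner sequence of a countable amenable group has a subsequence whose Fej\'er means satisfy the weak type $(1,1)$ maximal inequality on the group von Neumann algebra, and converge bilaterally almost uniformly on $L_1$. This was known only on $L_p$ for $p>1$. For groups of polynomial growth one may use the balls of any lacunary sequence of radii, while the means over all balls converge on $L\log^4L$. The proofs rest on a nondoubling Calder\'on-Zygmund decomposition for matrices that requires no filtration.
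\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a countable group and let $\mathcal{L}(\Gamma)$ be the von Neumann algebra generated by its left regular representation $(u_\gamma)_{\gamma\in\Gamma}$. The \emph{Fej\'er mean} of a finite nonempty set $F\subset\Gamma$ is the Fourier multiplier
\[
T_F\Big(\sum_\gamma \widehat{x}(\gamma)u_\gamma\Big)=\sum_\gamma \frac{|F\cap\gamma F|}{|F|}\,\widehat{x}(\gamma)u_\gamma .
\]
Its symbol is finitely supported and positive definite, so $T_F$ is a unital, completely positive, trace preserving map. The symbols of a sequence $(F_n)$ tend to $1$ exactly when $(F_n)$ is a (left) F\o lner sequence. For intervals in $\mathbb{Z}$ these are the classical Fej\'er means, and Lebesgue's theorem says that they converge almost everywhere for every integrable function. We ask whether every amenable group has a F\o lner sequence with the analogous property.

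The closest earlier work is by Hong, Wang and Wang \cite{HWW}. For every countable amenable group they found finitely supported positive definite multipliers that converge pointwise on $L_p$ for all $p>1$. For balls in two-step nilpotent groups they treated dyadic radii when $p>1$ and all radii when $p>3/2$. Their method interpolates with $L_2$ estimates and does not reach $p=1$. The endpoint is known in special situations, such as the square Fej\'er means on quantum tori \cite{CXY}. For general amenable groups it has, to our knowledge, remained open. In this paper we settle it.

Our starting point is the Calder\'on-Zygmund decomposition of Conde-Alonso and L\'opez-S\'anchez \cite{CL} for operator-valued functions and arbitrary measures, which builds on \cite{LMP,Par}. We take three ideas from it. Cuculescu's projections \cite{Cuc} are split into pieces living on single cubes. Without doubling a stopped average may exceed the stopping level by any amount, and this gives rise to a third term $\beta$ that is estimated only in trace. Finally, the interaction of two scales is sorted by their distance: nearby scales are simply counted, and distant ones are handled by localization. We apply these ideas to matrices indexed by $\Gamma$, with diagonal blocks in place of cubes.

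We fix a von Neumann algebra $\M$ with a faithful normal tracial state $\nu$, and let $T_F$ act on $\NN=\M\overline{\otimes}\mathcal{L}(\Gamma)$, whose tracial state is denoted by $\varphi$. No constant will depend on $\M$, and the reader may take $\M=\mathbb{C}$. A sequence $(T_n)$ of positive maps is of \emph{weak type $(p,p)$} if for all $x\in L_p(\NN)_+$ and $\lambda>0$ there is a projection $e\in\NN$ with
\[
eT_n(x)e\le\lambda\quad\text{for all }n,\qquad \varphi(1-e)\le C\lambda^{-p}\|x\|_p^p.
\]
It is of \emph{strong type $(p,p)$} if for every such $x$ there is $a\in L_p(\NN)_+$ with $T_n(x)\le a$ for all $n$ and $\|a\|_p\le C\|x\|_p$. A sequence $x_n$ converges to $x$ \emph{bilaterally almost uniformly} (b.a.u.) if there are projections $e$ with $\varphi(1-e)$ arbitrarily small and $\|e(x_n-x)e\|_\infty\to0$. When $\NN$ is commutative this is almost everywhere convergence.

Some more notation is needed for the decomposition. A set $A\subset\Gamma$ \emph{cuts} $S$ if $S$ meets both $A$ and its complement. For finite sets $S$ and $A\neq\emptyset$ put
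\[
c(S,A)=\#\{y\in\Gamma: Ay\text{ cuts }S\},\qquad \theta(S,A)=\frac{c(S,A)}{|A|}.
\]
Two sequences $(F_n)$, $(D_n)$ of finite nonempty sets form an \emph{admissible pair} if the sets $F_n^+=F_n\cup\bigcup_{k<n}D_kD_k^{-1}F_n$ satisfy
\begin{equation}\label{eq:adm}
|F_n^+|\le 2|F_n|\qquad\text{and}\qquad\theta(F_n^+,D_n)\le\tfrac12 .
\end{equation}
Given a finite set $\Lambda\subset\Gamma$, let $\A$ be the algebra of $\Lambda\times\Lambda$ matrices over $\M$, with the trace $\tau=\mathrm{Tr}\otimes\nu$. For $S\subset\Gamma$, we denote by $1_S\in\A$ the diagonal projection onto $S\cap\Lambda$. We write $|a|^2=a^*a$.

\begin{mainthm}\label{thm:A}
Let $(F_n)$, $(D_n)$ be an admissible pair, $f\in\A_+$, $\lambda>0$ and $N\ge1$. There are partitions $\D_1,\dots,\D_N$ of $\Gamma$, each cell of $\D_k$ being contained in a right translate of $D_k$, and pairwise orthogonal projections $p_{k,Q}\le 1_Q$ $(k\le N$, $Q\in\D_k)$ with the following properties. If $p_k=\sum_Qp_{k,Q}$ and $q=1-\sum_kp_k$, then $\tau(1-q)\le\tau(f)/\lambda$. Moreover, whenever $n\le N$, $y\in\Gamma$ and $S\subset F_ny$,
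\[
f^{1/2}1_S\,q=g+b+\beta,
\]
where
\begin{enumerate}[\normalfont(a)]\itemsep=.15cm
\item $|g|^2\le2\lambda\,q1_Sq$;
\item $b=\sum_{k<n}f^{1/2}p_k1_Sq$, and $p_{k,Q}1_Sq=0$ unless $S$ cuts $Q$;
\item $\beta=f^{1/2}s_{n,y}1_Sq$, for projections $s_{n,y}$ that do not depend on $S$ and satisfy
\[
\sum_{n\le N}\frac1{|F_n|}\sum_{y\in\Gamma}\tau(s_{n,y}f)\le8\,\tau(f).
\]
\end{enumerate}
\end{mainthm}

Unlike in \cite{CL}, the partitions are not nested, so there is no martingale. Nested partitions of amenable groups were combined with the nondoubling decomposition of \cite{CCP} by Cadilhac and Wang \cite{CW}, who studied ergodic averages of group actions rather than Fourier multipliers. Here each partition is drawn at random after the earlier projections have been fixed. It need only capture a fixed proportion of the excess of $f$ at its scale, because that proportion pays for the whole of $\beta$. Making a fresh random choice at every scale is an idea of Lindenstrauss \cite{Lin}.

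Our second result is the endpoint theorem. Its hypothesis is a Dini condition on the boundaries of the F\o lner sets:
\begin{equation}\label{eq:dini}
\sum_{h\ge1}\varepsilon(h)<\infty,\qquad\text{where}\quad\varepsilon(h)=\sup_{n\ge1}\,\theta\big(F_nF_n^{-1}F_n,\,F_{n+h}\big).
\end{equation}

\begin{mainthm}\label{thm:B}
Let $(F_n)$ be a F\o lner sequence in $\Gamma$ satisfying \eqref{eq:dini}. Then $(T_{F_n})$ is of weak type $(1,1)$, with a constant depending only on $\varepsilon$, and
\[
T_{F_n}x\longrightarrow x\quad\text{b.a.u. for every }x\in L_1(\NN).
\]
Every F\o lner sequence has a subsequence satisfying \eqref{eq:dini}. In particular, the conclusion holds along some F\o lner sequence in every countable amenable group.
\end{mainthm}

When $\Gamma$ has polynomial growth there is a natural choice of sets, namely the balls $B_n$ for the word length of a finite symmetric generating set. Put $\psi(t)=t(1+\log_2t)^4$ for $t>1$ and $\psi(t)=0$ for $0\le t\le1$.

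\begin{mainthm}\label{thm:C}
Let $\Gamma$ be a finitely generated group of polynomial growth.
\begin{enumerate}[\normalfont(a)]\itemsep=.15cm
\item If $(r_n)$ are positive integers with $\inf_nr_{n+1}/r_n>1$, then $(T_{B_{r_n}})$ is of weak type $(1,1)$ and converges b.a.u. on $L_1(\NN)$.
\item The same is true of the means $\frac1n\sum_{j=1}^nT_{B_j}$, $n\ge1$.
\item For $x\in L_1(\NN)_+$ and $\lambda>0$ there is a projection $e$ such that
\[
eT_{B_n}(x)e\le C\lambda\quad\text{for all }n\ge1,\qquad\varphi(1-e)\le C\varphi\big(\psi(x/\lambda)\big).
\]
The full sequence $(T_{B_n})$ is of strong type $(p,p)$ for every $1<p<\infty$, and $T_{B_n}x\to x$ b.a.u. for every $x\in L\log^4L(\NN)$.
\end{enumerate}
\end{mainthm}

\begin{remark}
Condition \eqref{eq:dini} plays the role of Z\'o's condition for approximate identities \cite{Zo}, which was recently extended to operator-valued functions in \cite{HWWX}. It cannot be replaced by the temperedness condition of \cite{Lin}, even for $\Gamma=\mathbb{Z}$; see Remark \ref{rem:tempered}.
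\end{remark}

\begin{remark}
Part (c) of Theorem \ref{thm:C} removes the restrictions on the step and on $p$ in \cite{HWW}. It falls short of the endpoint: we do not know whether the full sequence $(T_{B_n})$ is of weak type $(1,1)$.
\end{remark}

\section{The Calder\'on-Zygmund decomposition}

In this section we prove Theorem \ref{thm:A}. We begin with some elementary facts about cuts. The number $c(S,A)$ increases with $S$ and does not change if $S$ is translated on the right. If $S\ne\emptyset$, the number of $y$ for which $Ay$ meets $S$ is $|S^{-1}A|\ge|A|$, and at most $|A|$ of these translates contain $S$. Hence
\begin{equation}\label{eq:cuts}
|S^{-1}A|\le\big(1+\theta(S,A)\big)|A|,\qquad \theta(S,A)<1\ \Longrightarrow\ SS^{-1}\subset AA^{-1}.
\end{equation}
Indeed, if $\theta(S,A)<1$ then some translate $Ay$ contains $S$. We shall also use repeatedly that in $\A$
\begin{equation}\label{eq:count}
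\sum_{y\in\Gamma}1_{Sy}=|S|\,1 .
\end{equation}
Only finitely many terms of this sum are nonzero.

The partitions come from the following standard construction; see \cite{CKR,NT}.

\begin{lemma}\label{lem:random}
Let $D\subset\Gamma$ be finite and nonempty. There is a random partition of $\Gamma$ whose cells are contained in right translates of $D$, such that every finite nonempty set $S$ lies in a single cell with probability at least $1-\theta(S,D)$.
\end{lemma}

\begin{proof}
Give the points $y\in\Gamma$ independent labels, uniformly distributed in $[0,1]$. Assign to $\gamma\in\Gamma$ the point $y$ of least label among those with $\gamma\in Dy$. The cells are the fibres of this assignment. Among the points $y$ for which $Dy$ meets $S$, consider the one of least label. If $S\subset Dy$ for this point, then $S$ lies in one cell. The probability that $Dy$ cuts $S$ instead is $c(S,D)/|S^{-1}D|\le\theta(S,D)$.
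\end{proof}

\subsection*{Proof of Theorem \ref{thm:A}}
We construct $\D_n$ and the projections $p_{n,Q}$ by induction. Suppose this has been done for all $k<n$, and put $q_{n-1}=1-\sum_{k<n}p_k$, so that $q_0=1$.

We first measure the excess of $f$ at scale $n$. For $y\in\Gamma$ let $r_y$ be the range projection of $q_{n-1}1_{F_ny}$. Since $p_{k,Q}\le1_Q$,
\[
q_{n-1}1_{F_ny}=1_{F_ny}-\sum_{k<n}\ \sum_{\substack{Q\in\D_k\\ Q\cap F_ny\ne\emptyset}}p_{k,Q}1_{F_ny}.
\]
Each cell $Q$ in this sum lies in a right translate of $D_k$ that meets $F_ny$, hence in $D_kD_k^{-1}F_ny$. Therefore
\begin{equation}\label{eq:local}
r_y\le q_{n-1}\qquad\text{and}\qquad r_y\le1_{F_n^+y}.
\end{equation}
Define the spectral projection $s_{n,y}=\chi_{(2\lambda,\infty)}(r_yfr_y)\le r_y$. It satisfies
\begin{equation}\label{eq:excess}
(r_y-s_{n,y})f(r_y-s_{n,y})\le2\lambda,\qquad \tau(s_{n,y}f)\ge2\lambda\,\tau(s_{n,y}).
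\end{equation}

Next let $\D$ be the random partition of Lemma \ref{lem:random} for $D=D_n$. For $Q\in\D$ put
\[
r_Q=q_{n-1}\wedge1_Q,\qquad p_Q=\chi_{(\lambda,\infty)}(r_Qfr_Q),\qquad W_Q=\frac1{|F_n^+|}\sum_{y:\,F_n^+y\subset Q}s_{n,y}.
\]
The projections $p_Q\le r_Q$ are pairwise orthogonal, lie under $q_{n-1}$, and satisfy $\lambda\tau(p_Q)\le\tau(p_Qf)$. By \eqref{eq:local} and \eqref{eq:count} we have $0\le W_Q\le1$ and $W_Q=r_QW_Qr_Q$. The positive part of $r_Q(f-\lambda)r_Q$ is $p_Q(f-\lambda)p_Q$, so
\[
\tau(p_Qf)\ge\tau\big(p_Q(f-\lambda)\big)\ge\tau\big(W_Q(f-\lambda)\big)\ge\tfrac12\,\tau(W_Qf),
\]
where the last step uses \eqref{eq:excess}. The projections $s_{n,y}$ do not depend on $\D$. By Lemma \ref{lem:random} and \eqref{eq:adm}, each set $F_n^+y$ lies in a single cell with probability at least $1/2$. Summing over $Q$ and taking expectations, we get
\[
\mathbb{E}\sum_{Q\in\D}\tau(p_Qf)\ge\frac1{4|F_n^+|}\sum_y\tau(s_{n,y}f)\ge\frac1{8|F_n|}\sum_y\tau(s_{n,y}f).
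\]
Choose as $\D_n$ a realization for which the sum on the left is at least its expectation, and set $p_{n,Q}=p_Q$. This completes the induction.

Since the $p_n$ are pairwise orthogonal, $\sum_n\tau(p_nf)\le\tau(f)$. This gives both $\lambda\tau(1-q)\le\tau(f)$ and the inequality in (c).

Now let $S\subset F_ny$, and let $r_y$ be the projection used at step $n$. Then $q_{n-1}1_S=r_yq_{n-1}1_S$ and $s_{n,y}q_{n-1}=s_{n,y}$. Hence
\[
f^{1/2}1_Sq=f^{1/2}(r_y-s_{n,y})q_{n-1}1_Sq+f^{1/2}(1-q_{n-1})1_Sq+f^{1/2}s_{n,y}1_Sq .
\]
These three terms are $g$, $b$ and $\beta$. Part (a) follows from \eqref{eq:excess}. For (b), if $Q\cap S=\emptyset$ then $p_{k,Q}1_S=0$, and if $Q\subset S$ then $p_{k,Q}1_Sq=p_{k,Q}q=0$. \qed

\section{Fej\'er means along F\o lner sequences}

We now prove Theorem \ref{thm:B}. The matrix counterpart of $T_F$ is
\[
\Phi_F(f)=\frac1{|F|}\sum_{y\in\Gamma}1_{Fy}\,f\,1_{Fy},\qquad f\in\A .
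\]
It multiplies the entry $(\gamma,\gamma')$ of $f$ by $|F\cap\gamma\gamma'^{-1}F|/|F|$. For use in Section \ref{sec:poly} we consider slightly more general maps. A \emph{weight system} for $(F_n)$ is a family of numbers $w_{n,S}\ge0$, indexed by $n\ge1$ and the nonempty sets $S\subset F_n$, such that $\sum_{S\ni\gamma}w_{n,S}\le1$ for all $n$ and $\gamma$. For such a system and an integer $H\ge0$ we put
\begin{align*}
\Psi_n(f)&=\frac1{|F_n|}\sum_{y\in\Gamma}\sum_{S}w_{n,S}\,1_{Sy}\,f\,1_{Sy},\\
\Theta_H&=\sup_{k\ge1}\sum_{n>k+H}\frac1{|F_n|}\sum_Sw_{n,S}\,c(F_k,S).
\end{align*}

\begin{proposition}\label{prop:matrix}
Assume \eqref{eq:dini}, and choose $h_0\geq 1$ with $\sum_{h\ge h_0}\varepsilon(h)\le\frac12$. For $f\in\A_+$, $\lambda>0$ and $N\ge1$ there is a projection $q$ with $\tau(1-q)\le2h_0\tau(f)/\lambda$ that has the following property. For every weight system and every $H\ge0$ with $\Theta_H<\infty$ there is $Y\in\A_+$ such that
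\[
q\Psi_n(f)q\le8\lambda+Y\quad(n\le N),\qquad\tau(Y)\le8h_0(8+H+\Theta_H)\,\tau(f).
\]
\end{proposition}

\begin{proof}
Split the indices into residue classes modulo $2h_0$. For $1\le i\le2h_0$ put
\[
F'_n=F_{i+2h_0(n-1)},\qquad D'_n=F_{i+h_0+2h_0(n-1)}.
\]
If $k<n$, the index of $F_n'$ in the original sequence exceeds that of $D_k'$ by $h=(2(n-k)-1)h_0$. Both $D'_k$ and $D_k'D_k'^{-1}$ have a right translate inside $D_k'D_k'^{-1}D_k'$. So \eqref{eq:cuts} gives
\[
|D_k'D_k'^{-1}F_n'\setminus F_n'|\le\varepsilon(h)|F_n'|\qquad\text{and}\qquad D_k'D_k'^{-1}\subset F_n'F_n'^{-1}.
\]
Thus $|(F_n')^+|\le\frac32|F_n'|$ and $(F_n')^+\subset F_n'F_n'^{-1}F_n'$. The inclusion yields $\theta((F_n')^+,D_n')\le\varepsilon(h_0)\le\frac12$. Hence $(F_n')$, $(D_n')$ is an admissible pair.

We treat one class, and from now on $\Psi_n$ and $w_{n,S}$ are numbered within that class. Apply Theorem \ref{thm:A}. For $S\subset F_n'$ write $f^{1/2}1_{Sy}q=g+b+\beta$. By part (b) of the theorem, $b=b'+b''$ with
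\begin{align*}
b'&=f^{1/2}\pi_n1_{Sy}q,&\pi_n&=\sum_{n-H\le k<n}p_k,\\
b''&=f^{1/2}\pi_n(Sy)1_{Sy}q,&\pi_n(Sy)&=\sum_{k<n-H}\ \sum_{\substack{Q\in\D_k\\ Sy\text{ cuts }Q}}p_{k,Q}.
\end{align*}
Both $\pi_n$ and $\pi_n(Sy)$ are projections. Abbreviate the operation $|F_n'|^{-1}\sum_y\sum_Sw_{n,S}$ by $\mathrm{Av}_n$. By \eqref{eq:count}, $\mathrm{Av}_n1_{Sy}\le1$. The operator inequality $|\sum_{j=1}^ma_j|^2\le m\sum_{j=1}^m|a_j|^2$ and part (a) give, for $n\le N$,
\[
q\Psi_n(f)q=\mathrm{Av}_n|f^{1/2}1_{Sy}q|^2\le8\lambda+Y,\qquad
Y=4\sum_{n\le N}\mathrm{Av}_n\big(|\beta|^2+|b'|^2+|b''|^2\big).
\]

We estimate the trace of the three parts of $Y$. For fixed $y$ we have $\sum_Sw_{n,S}1_{Sy}\le1$, so part (c) gives
\[
\sum_n\mathrm{Av}_n\,\tau|\beta|^2\le\sum_n\mathrm{Av}_n\,\tau(s_{n,y}fs_{n,y}1_{Sy})\le\sum_n\frac1{|F_n'|}\sum_y\tau(s_{n,y}f)\le8\tau(f).
\]
For the nearby scales, each $p_k$ occurs in at most $H$ of the projections $\pi_n$, so
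\[
\sum_n\mathrm{Av}_n\,\tau|b'|^2\le\sum_n\tau\big(\pi_nf\pi_n\,\mathrm{Av}_n1_{Sy}\big)\le\sum_n\tau(\pi_nf)\le H\tau(f).
\]
For the distant scales we use $\tau|b''|^2\le\tau(\pi_n(Sy)f)$, together with $c(Q,S)\le c(D_k',S)$ for $Q\in\D_k$:
\[
\sum_n\mathrm{Av}_n\,\tau|b''|^2\le\sum_k\tau(p_kf)\sum_{n>k+H}\frac1{|F_n'|}\sum_Sw_{n,S}\,c(D_k',S)\le\Theta_H\,\tau(f).
\]
The last step holds because $(2(n-k)-1)h_0\ge n-k>H$. Hence $\tau(Y)\le4(8+H+\Theta_H)\tau(f)$.

Finally, take for $q$ the infimum of the $2h_0$ projections obtained in this way, and for $Y$ the sum of the $2h_0$ majorants compressed by $q$.
\end{proof}

The proposition is used through the following observation. If $qaq\le t+Y$ with $a,Y\ge0$, then the projection $e=q\wedge\chi_{[0,\lambda]}(Y)$ satisfies
\begin{equation}\label{eq:cheb}
eae\le t+\lambda,\qquad\tau(1-e)\le\tau(1-q)+\tau(Y)/\lambda .
\end{equation}

To return from matrices to the group algebra we adapt the F\o lner transference of Neuwirth and Ricard \cite{NR} to maximal inequalities. Regard $\NN$ as a subalgebra of $\M\overline{\otimes}\mathcal{B}(\ell_2\Gamma)$ and let $j_\Lambda:\NN\to\A$ be the compression to $\Lambda$, that is, $j_\Lambda(x)=(\widehat{x}(\gamma\gamma'^{-1}))_{\gamma,\gamma'\in\Lambda}$. This map is unital and completely positive, and
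\[
\tau(j_\Lambda x)=|\Lambda|\,\varphi(x),\qquad j_\Lambda T_F=\Phi_Fj_\Lambda .
\]

\begin{lemma}\label{lem:transfer}
Let $\Gamma$ be amenable, $(x_n)\subset\NN_+$ and $t,\kappa>0$. Suppose that for every finite $\Lambda$ and every $N$ there is a projection $e\in\A$ with $\tau(1-e)\le\kappa|\Lambda|$ and $e\,j_\Lambda(x_n)e\le t$ for $n\le N$. Then there is a projection $e\in\NN$ with $\varphi(1-e)\le2\kappa$ and $ex_ne\le4t$ for all $n$.
\end{lemma}

\begin{proof}
Let $(\Lambda_i)$ be a F\o lner sequence. Write $j_i=j_{\Lambda_i}$, and let $e_i$ be the projection given for $\Lambda_i$ and $N=i$. Limits below are taken along a free ultrafilter. The functional $z\mapsto\lim_i|\Lambda_i|^{-1}\tau(e_ij_i(z))$ is positive and dominated by $\varphi$. It therefore equals $z\mapsto\varphi(az)$ for some $a\in\NN$ with $0\le a\le1$, and $\varphi(1-a)\le\kappa$.

For $z,z'\in\NN$, the difference $j_i(zz')-j_i(z)j_i(z')$ factors through the part of $z'$ that maps $\Lambda_i$ to its complement. Thus
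\[
\|j_i(zz')-j_i(z)j_i(z')\|_2^2\le\|z\|_\infty^2\sum_\gamma\|\widehat{z'}(\gamma)\|_2^2\,|\gamma\Lambda_i\setminus\Lambda_i|=o(|\Lambda_i|).
\]
Consequently, for $z_1,z_2\in\NN$,
\[
\varphi(z_1^*x_n^{1/2}az_2)=\lim_i\frac1{|\Lambda_i|}\tau\big(j_i(z_1)^*j_i(x_n^{1/2})\,e_i\,j_i(z_2)\big).
\]
By the Kadison-Schwarz inequality, $\|j_i(z)\|_2^2\le|\Lambda_i|\|z\|_2^2$, and $\|j_i(x_n^{1/2})e_i\|_\infty^2\le t$ for $i\ge n$. So the limit has modulus at most $\sqrt t\,\|z_1\|_2\|z_2\|_2$, which means that $\|x_n^{1/2}a\|_\infty\le\sqrt t$.

Let $e=\chi_{[1/2,1]}(a)$. Then $1-e\le2(1-a)$, and $e=aa'$ with $\|a'\|_\infty\le2$. Both conclusions follow.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:B}}
Take $w_{n,F_n}=1$, all other weights zero, and $H=0$. Then $\Psi_n=\Phi_{F_n}$ and $\Theta_0\le\sum_h\varepsilon(h)$. Let $x\in\NN_+$ and apply Proposition \ref{prop:matrix} and \eqref{eq:cheb} to $f=j_\Lambda x$. We obtain a projection $e\in\A$ with
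\[
e\,j_\Lambda(T_{F_n}x)\,e\le9\lambda\quad(n\le N),\qquad\tau(1-e)\le C|\Lambda|\,\varphi(x)/\lambda .
\]
Lemma \ref{lem:transfer} now gives the weak type inequality for bounded $x$. A general $x\in L_1(\NN)_+$ is the sum of bounded positive spectral pieces $x_j$, $j\ge0$, with $\|x_j\|_1\le4^{-j}\|x\|_1$. Apply the inequality to $x_j$ at level $2^{-j-1}\lambda$ and take the infimum of the resulting projections. This proves the weak type $(1,1)$.

For convergence, write $T_n=T_{F_n}$ and use the usual Banach principle in the following form. Suppose that for every $\eta>0$ one can write $x=x'+x''$, where $T_nx'\to x'$ b.a.u. and some projection $e$ satisfies
\begin{equation}\label{eq:banach}
\varphi(1-e)\le\eta,\qquad\sup_n\|e(T_nx''-x'')e\|_\infty\le\eta .
\end{equation}
Then $T_nx\to x$ b.a.u. To see this, let $\eta$ run through a sequence with small sum, and take the infimum of these projections and of those that witness the convergence for each $x'$.

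If $x'$ has finitely many nonzero Fourier coefficients, all in $\M$, then $\|T_nx'-x'\|_\infty\to0$ by the F\o lner property. Such elements are dense in $L_1(\NN)$. If $\|x''\|_1$ is small enough, then \eqref{eq:banach} follows from the weak type inequality and Chebyshev's inequality, applied to the positive and negative parts of the real and imaginary parts of $x''$. Hence $T_nx\to x$ b.a.u. for all $x\in L_1(\NN)$.

Finally, for any finite set $S$,
\[
c(S,F)\le\sum_{\gamma,\gamma'\in S}|F\setminus\gamma\gamma'^{-1}F|.
\]
So $\theta(S,F_n)\to0$ along every F\o lner sequence. We may therefore choose a subsequence inductively so that $\theta(F_kF_k^{-1}F_k,F_n)\le2^{-n}$ for all $k<n$. It satisfies $\varepsilon(h)\le2^{-h}$. \qed

\section{Groups of polynomial growth}\label{sec:poly}

In this section $\Gamma$ has polynomial growth, and constants depend only on $\Gamma$ and its generating set. We use the right invariant metric $d(\gamma,\gamma')=|\gamma\gamma'^{-1}|$, so that $B_ry$ is the closed ball of radius $r$ about $y$. We set $B_r=\emptyset$ for $r<0$. By the theorems of Gromov and Bass \cite{Gro,Bass}, $|B_r|$ is comparable to a power of $1+r$. The next estimate is known \cite{Tes}; we recall the short proof.

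\begin{lemma}\label{lem:annulus}
There is $0<\delta\le1$ such that, for all integers $r,t\ge1$,
\[
|B_r\setminus B_{r-t}|\le C(t/r)^\delta|B_r|.
\]
In particular, $\theta(B_t,B_r)\le C(t/r)^\delta$ for $1\le t\le3r$.
\end{lemma}

\begin{proof}
Fix $r$ and put $a(t)=|B_r\setminus B_{r-t}|$. Let $3t\le r$, and let $Z$ be a maximal subset of the sphere of radius $r-2t$ with mutual distances at least $2t$. The balls $B_{t-1}z$, $z\in Z$, are disjoint and lie in $B_{r-t}\setminus B_{r-3t}$. Following geodesics, we see that the balls $B_{4t}z$ cover $B_r\setminus B_{r-t}$. Hence $a(t)\le C(a(3t)-a(t))$, that is, $a(t)\le\frac{C}{1+C}a(3t)$. Iteration gives the first claim. For the second, note that $B_ry$ can cut $B_t$ only if $y\in B_{r+t}\setminus B_{r-t}$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:C}}
By Lemma \ref{lem:annulus}, the balls form a F\o lner sequence, and for lacunary radii $\varepsilon(h)$ decays exponentially. So (a) follows from Theorem \ref{thm:B}.

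For the rest of the proof put $F_K=B_{2^K}$, $K\ge1$. This sequence satisfies \eqref{eq:dini}. If $2^{K-1}\le j\le2^K$, then
\begin{equation}\label{eq:ballcut}
|F_K|\le C|B_j|\qquad\text{and}\qquad c(F_k,B_j)\le C2^{-\delta(K-k)}|F_K|\quad(k<K).
\end{equation}

To prove (b), give the weight $2^{-(K-1)}$ to each ball $B_j$ with $2^{K-1}\le j<2^K$, adding the weights if two balls coincide. By \eqref{eq:ballcut} we have $\Theta_0\le C$, and for $f\ge0$
\[
\frac1n\sum_{j=1}^n\Phi_{B_j}(f)\le C\sum_{K:\,2^{K-1}\le n}\frac{2^{K-1}}n\,\Psi_K(f).
\]
The coefficients on the right have a bounded sum. We conclude exactly as in the proof of Theorem \ref{thm:B}.

For (c) we use the Rademacher-Menshov chaining argument. Fix an integer $H\ge1$. Let $\mathcal{S}_{K,0}=\{B_{2^{K-1}}\}$. For $1\le l\le K-1$ let $\mathcal{S}_{K,l}$ consist of the nonempty shells among
\[
B_{2^{K-1}+j2^{K-1-l}}\setminus B_{2^{K-1}+(j-1)2^{K-1-l}},\qquad1\le j\le2^l,
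\]
and for $l\ge K$ let $\mathcal{S}_{K,l}$ be empty. Each family consists of disjoint subsets of $F_K$. For fixed $l$, giving the weight $1$ to the members of $\mathcal{S}_{K,l}$ therefore defines a weight system. Call the corresponding maps $\Psi_{K,l}$.

A shell can cut a set only if one of its two bounding balls does. So for $l\le H$ and $H'=\lceil H/\delta\rceil$, \eqref{eq:ballcut} gives
\begin{equation}\label{eq:theta}
\Theta_{H'}\le C2^H\sum_{h>H'}2^{-\delta h}\le C .
\end{equation}

Let $2^{K-1}\le n<2^K$, and let $n'$ be obtained from $n$ by replacing all but the leading $H+1$ binary digits by zero. Then $B_{n'}$ is a disjoint union of sets taken from $\mathcal{S}_{K,0},\dots,\mathcal{S}_{K,H}$, at most one from each family. The remainder $R=B_n\setminus B_{n'}$ satisfies $|R|\le C2^{-\delta H}|B_n|$ by Lemma \ref{lem:annulus}. For $f\in\A_+$ we thus have
\[
1_{B_ny}f1_{B_ny}\le2(H+1)\sum_{l=0}^H\sum_{S\in\mathcal{S}_{K,l}}1_{Sy}f1_{Sy}+2\|f\|_\infty1_{Ry}.
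\]
Summing over $y$ and using \eqref{eq:count} and \eqref{eq:ballcut}, we obtain
\[
\Phi_{B_n}(f)\le CH\sum_{l=0}^H\Psi_{K,l}(f)+C2^{-\delta H}\|f\|_\infty .
\]

Apply Proposition \ref{prop:matrix} at level $\lambda/H^2$, with $H'$ in place of $H$. The projection $q$ is the same for every $l$, and $\tau(1-q)\le CH^2\tau(f)/\lambda$. By \eqref{eq:theta}, each of the $H+1$ majorants has trace at most $CH\tau(f)$. Hence, for $n\le N$,
\[
q\Phi_{B_n}(f)q\le C\lambda+C2^{-\delta H}\|f\|_\infty+Y,\qquad\tau(Y)\le CH^3\tau(f).
\]
Now use \eqref{eq:cheb} and Lemma \ref{lem:transfer}, noting that $\|j_\Lambda x\|_\infty\le\|x\|_\infty$, and replace $H$ by $\lceil H/\delta\rceil$. We find that for every $x\in\NN_+$ with $\|x\|_\infty\le2^H\lambda$ there is a projection $e\in\NN$ such that
\begin{equation}\label{eq:restricted}
eT_{B_n}(x)e\le C\lambda\quad\text{for all }n,\qquad\varphi(1-e)\le CH^3\varphi(x)/\lambda .
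\end{equation}

For general $x\in L_1(\NN)_+$ write
\[
x=x\chi_{[0,\lambda]}(x)+\sum_{j\ge0}x_j,\qquad x_j=x\chi_{I_j}(x/\lambda),\qquad I_j=\big(2^{2^j-1},2^{2^{j+1}-1}\big].
\]
The means of the first term are at most $\lambda$. To $x_j$ we apply \eqref{eq:restricted} at level $2^{-j}\lambda$, with $H=2^{j+2}$, and obtain a projection $e_j$. Since $2^j\le1+\log_2t$ on $I_j$, the projection $e=\bigwedge_je_j$ satisfies
\[
eT_{B_n}(x)e\le C\lambda,\qquad\varphi(1-e)\le C\sum_j2^{4j}\varphi(x_j)/\lambda\le C\varphi\big(\psi(x/\lambda)\big).
\]
This is the inequality in (c).

As $\psi(t)\le C_pt^p$, the sequence $(T_{B_n})$ is of weak type $(p,p)$ for every $p>1$. The interpolation theorem of Junge and Xu \cite[Theorem 3.1]{JX} states that a sequence of positive linear maps of weak type $(p_0,p_0)$ that is uniformly bounded on $L_\infty$ is of strong type $(p,p)$ for $p_0<p<\infty$. The strong type inequalities follow.

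The weak type $(2,2)$ and the criterion \eqref{eq:banach} give b.a.u. convergence on $L_2(\NN)$. The space $L\log^4L(\NN)$ is spanned by its positive elements. For such an element $x$, take $x''=x\chi_{(t,\infty)}(x)$ and $x'=x-x''$, which is bounded. For fixed $\lambda$, both $\varphi(\psi(x''/\lambda))$ and the trace of the support of $x''$ tend to $0$ as $t\to\infty$. So \eqref{eq:banach} holds for large $t$, and the proof is complete. \qed

\begin{remark}\label{rem:tempered}
For ergodic averages of measure preserving actions it suffices that the F\o lner sequence be tempered, meaning $|\bigcup_{k<n}F_k^{-1}F_n|\le C|F_n|$ \cite{Lin}. This is false for Fej\'er means. In $\mathbb{Z}$, let $L_n=4^n$ and
\[
F_n=\{0,\dots,n-1\}+2n\{0,\dots,L_n-1\}.
\]
This is a F\o lner sequence, and it is tempered with $C=4$ because $F_k\subset[0,2|F_n|)$ for $k\le n$. On $\mathbb{R}/\mathbb{Z}$, the map $T_{F_n}$ is convolution with
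\[
K_n(t)=\frac1{nL_n}\Big(\frac{\sin\pi nt}{\sin\pi t}\Big)^2\Big(\frac{\sin2\pi nL_nt}{\sin2\pi nt}\Big)^2 .
\]
On the interval $|t-\frac1{2n}|\le\frac1{8nL_n}$ we have $K_n\ge c\,nL_n$, so $K_n$ has mass at least $c/4$ there. Let $N$ be large, $w=N^{-3}$, and let $f$ be the indicator function of $[-2w,2w]$. For $N\le n\le2N$ we get $T_{F_n}f\ge c/4$ on $[\frac1{2n}-w,\frac1{2n}+w]$. These intervals are disjoint and have total length at least $2Nw$, while $\|f\|_p^p=4w$. Hence $(T_{F_n})$ is not of weak type $(p,p)$ for any $p<\infty$.
\end{remark}

\end{document}
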